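\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathcal L}
\newcommand{\bu}{\mathbf u}
\newcommand{\bff}{\mathbf f}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}\par\nopagebreak\smallskip\noindent}

\title{On the convective instability of laminar flows in a channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a concave shear flow, such as plane Poiseuille flow, in an infinitely long channel with walls at rest. At large Reynolds number $R$ the flow is linearly unstable. We prove that the instability is convective and not absolute: every two-dimensional disturbance of finite energy that initially vanishes upstream of some point decays exponentially at each fixed position. The upstream edge of the growing wave packet moves downstream at a speed of exact order $R^{-2/7}$. The decay also holds for the wall-normal velocity of three-dimensional disturbances. We deduce that the response to a localized time-periodic force tends to a periodic state, which is exponentially amplified downstream in a range of frequencies.
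\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $D$ be the channel $\{|y|<1\}$ in $\R^N$, with coordinates $(x,y)$ if $N=2$ and $(x,y,z)$ if $N=3$. Let $U\in C^3([-1,1])$ satisfy
\begin{equation}\label{U}
U(\pm1)=0,\qquad \max_{[-1,1]}U''<0 .
\end{equation}
The main example is the Poiseuille flow $U=1-y^2$. No symmetry is required of $U$. Small disturbances $\bu=(u_1,\dots,u_N)$ of the flow $U(y)\mathbf e_1$ at Reynolds number $R$ obey
\begin{equation}\label{LNS}
\begin{cases}
\partial_t\bu+U\partial_x\bu+u_2U'\mathbf e_1+\nabla q=R^{-1}\Delta\bu,\quad \operatorname{div}\bu=0&\text{in }\R_+\times D,\\
\bu=0&\text{on }\R_+\times\partial D .
\end{cases}
\end{equation}
This system generates a semigroup $S(t)$ on $L^2_\sigma(D)$, the closure in $L^2$ of the smooth, compactly supported, divergence-free fields. Modes with $u_2=\phi(y)e^{st+\kappa x+i\gamma z}$ are governed by the Orr--Sommerfeld equation
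\begin{equation}\label{OS}
(s+\kappa U)(\phi''-\alpha^2\phi)-\kappa U''\phi=\frac1R\Big(\frac{d^2}{dy^2}-\alpha^2\Big)^2\phi,\qquad \alpha^2=\gamma^2-\kappa^2,
\end{equation}
for $\phi\in H^4\cap H^2_0(-1,1)$. Here $\gamma$ is real, and $\gamma=0$ when $N=2$.

The temporal stability theory takes $\kappa=i\alpha$ with $\alpha$ real. For symmetric analytic profiles, Grenier, Guo and Nguyen \cite{GGN} proved that there are unstable modes for $R^{-1/7}\lesssim\alpha\lesssim R^{-1/11}$. For symmetric profiles satisfying \eqref{U}, Almog and Helffer \cite{AH2} proved that the even modes are stable on both sides of this band when $\alpha R$ is large, up to a constant at its lower end and an arbitrarily small power at its upper end.

These results do not tell what happens at a given place in the channel. An instability is called \emph{absolute} if a localized disturbance can grow at a fixed position, and \emph{convective} if all growth is carried away \cite{Briggs,HM}. An absolutely unstable flow sustains its own oscillations. A convectively unstable flow only amplifies the noise that is fed into it, and can remain laminar when the noise is weak. We decide this alternative for all the flows \eqref{U} at large Reynolds number.

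\begin{theorem}\label{T1}
Let $U$ satisfy \eqref{U}. There exist positive $R_0$, $V_0$, $b_0$ and $\Upsilon$ with the following property. Let $R\ge R_0$ and $v_0=V_0R^{-2/7}$. There exists $C_R$ such that, if $N=2$ and $\bu_0\in L^2_\sigma(D)$ vanishes for $x<0$, then $\bu(t)=S(t)\bu_0$ satisfies
\begin{equation}\label{main}
\|\bu(t,x,\cdot)\|_{L^2(-1,1)}\le C_R\exp\big(-\Upsilon R^{-3/7}t-b_0R^{-1/7}(v_0t-x)\big)\,\|\bu_0\|_{L^2(D)}
\end{equation}
for all $t\ge1$ and $x\le v_0t$. If $N=3$, the same bound holds for $\|u_2(t,x,\cdot,\cdot)\|_{L^2((-1,1)\times\R)}$.
\end{theorem}

The exponent $2/7$ cannot be improved.

\begin{theorem}\label{T2}
Let $U$ satisfy \eqref{U} and let $N=2$. There exist $V_1>V_0$ and $\Upsilon_1>0$ such that, for every sufficiently large $R$, some compactly supported $\bu_0\in L^2_\sigma(D)$ vanishing for $x<0$ satisfies
\[
\|S(t)\bu_0\|_{L^2(\{V_0R^{-2/7}t<x<V_1R^{-2/7}t\})}\ge\exp(\Upsilon_1R^{-3/7}t)
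\]
for all sufficiently large $t$.
\end{theorem}

Instability waves are usually measured by forcing the flow periodically at a fixed place and recording their growth in $x$. This presupposes that the transient, which is itself unstable, leaves the region of observation. The next theorem justifies the procedure.

\begin{theorem}\label{T3}
Let $U$ satisfy \eqref{U}, and let $N=2$, $R\ge R_0$ and $\Omega\in\R$. Let $\bff\in L^2_\sigma(D)$ have compact support in $\{x\ge0\}$, and let $\bu$ solve \eqref{LNS} with the force $e^{-i\Omega t}\bff$ and with $\bu(0)=0$.
\begin{enumerate}
\item[(a)] There exists $\bu_\Omega$ such that, for all $X\in\R$ and $0\le b<b_0R^{-1/7}$,
\[
e^{i\Omega t}\bu(t)\to\bu_\Omega\quad\text{in }L^2(\{x<X\},e^{-2bx}dx\,dy)\quad\text{as }t\to\infty .
\]
\item[(b)] For every sufficiently large $\hat\Omega$ there exists $b_1>0$ such that, if $\Omega=\hat\Omega R^{-3/7}$ and $R$ is sufficiently large, then
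\[
\limsup_{X\to\infty}X^{-1}\log\|\bu_\Omega\|_{L^2(\{x<X\})}\ge b_1R^{-1/7}
\]
for all $\bff$ outside the kernel of a nonzero linear functional.
\end{enumerate}
\end{theorem}

All three theorems are linear and concern large $R$, and $C_R$ is not uniform in $R$. We do not locate the downstream edge of the wave packet.

\medskip
Deissler \cite{De} found numerically, over a finite range of Reynolds numbers, that the instability of Poiseuille flow is convective. This agrees with the experiments of Nishioka, Iida and Ichikawa \cite{NII}, who kept the flow laminar above the critical Reynolds number. The scales $R^{1/7}$, $R^{3/7}$ and $R^{-2/7}$ for length, time and speed belong to the formal theory of the lower neutral branch \cite{DR}. Smith \cite{Sm} identified $R^{1/7}$ as the length of upstream influence, and Bogdanova and Ryzhov \cite{BR} studied free and forced oscillations in the corresponding asymptotic model.

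Recent rigorous work on Poiseuille flow has dealt with real wave numbers. Li, Wang and Zhang \cite{LWZ} constructed both branches of the neutral curve, and Walters and Bassom \cite{WB} gave a rigorous enclosure of the critical Reynolds number. Bian and Grenier \cite{BG} studied the long-wave instabilities of shear layers in a half-plane. Guo and Yang \cite{GY} proved stability results for symmetric flows with a viscous inflow condition. The construction of particular modes, or of packets of them, cannot exclude absolute instability, since that requires control of the whole spectrum. To our knowledge, Theorem \ref{T1} is the first proof that the instability of Poiseuille flow is convective.

\subsection{Proof strategy}

Let $N=2$, and let $\hat\psi_0(\kappa)$ be the Laplace transform in $x$ of the initial stream function. Then
\begin{equation}\label{rep}
\psi(t,x,\cdot)=\frac1{2\pi i}\int_\Gamma e^{\kappa x}e^{tL_\kappa}\hat\psi_0(\kappa)\,d\kappa,
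\end{equation}
where the eigenvalues of $L_\kappa$ are the numbers $s$ in \eqref{OS}. Initially $\Gamma$ is the imaginary axis. Following Briggs \cite{Briggs}, we move it into $\Re\kappa>0$, to a position where the entire spectrum is stable. In the variable $k=R^{1/7}\kappa$ the new contour has three parts.
\begin{enumerate}
\item A small arc around the origin. It avoids the regime $\kappa R=O(1)$, where the viscosity acts across the whole channel.
\item Two segments on the rays $\arg k=\pm\pi/4$. With this angle, stability follows from elementary sign properties of $\Ai$ and $\Bi$.
\item Two curves $\Re k\approx|k|^{2/3}$. They are far enough from the imaginary axis to keep viscous critical layers near the walls. They are close enough to it that the damping at the walls dominates $|e^{\kappa x}|$ when $x\le v_0t$.
\end{enumerate}

We analyze \eqref{OS} by the scheme of Almog and Helffer \cite{AH1,AH2}, which separates an inviscid operator, a Schr\"odinger operator with Dirichlet conditions, and boundary terms that restore the no-slip condition. Their estimates are for real wave numbers, so we prove the ones we need in Sections \ref{S2}--\ref{S4}. In Section \ref{S5} we show that every eigenvalue that is not strongly damped tends to a root of an explicit relation, and we locate those roots. The theorems are proved in Section \ref{S6}.

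\section{The inviscid operator}\label{S2}

\subsection{Preliminaries}

We write $\|\cdot\|_p$ for the norm of $L^p(-1,1)$. Integrals without limits are over $(-1,1)$. Set
\[
d_\pm=1\mp y,\qquad d=\min(d_+,d_-),\qquad g_\pm=\mp U'(\pm1)>0 .
\]
By \eqref{U}, $d/C\le U\le Cd$. Complex conjugation preserves \eqref{OS}, so we may assume that $\theta:=\arg\kappa\in[0,\pi/2)$. We use the scaled parameters
\[
k=R^{1/7}\kappa,\qquad\hat\gamma=R^{1/7}\gamma,\qquad\hat s=R^{3/7}s,
\]
together with
\[
\delta=(R|\kappa|)^{-1/3}=R^{-2/7}|k|^{-1/3},\qquad \varepsilon=\frac1{R\kappa}=\delta^3e^{-i\theta},\qquad c=-\frac{s+\alpha^2/R}{\kappa}.
\]
Equation \eqref{OS} then becomes
\begin{equation}\label{OS2}
\LL\omega=U''\phi,\qquad\text{where }\ \omega=\phi''-\alpha^2\phi,\quad\LL=-\varepsilon\frac{d^2}{dy^2}+U-c .
\end{equation}

Let $\Upsilon_0>0$ be a small constant depending only on $U$. It will be fixed in Sections \ref{S3} and \ref{S4}.

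\begin{definition}
A sequence of parameters $(R,\kappa,\gamma,s)$ is \emph{admissible} if $R\to\infty$, $\Re\hat s\ge-\Upsilon_0|k|^{2/3}$, and one of the following holds:
\begin{enumerate}
\item[(A)] $k$ converges to a limit with positive real part;
\item[(B)] $|k|\to\infty$, $\cos\theta\to0$, and $\liminf|k|^{1/3}\cos\theta>0$.
\end{enumerate}
\end{definition}

The index of the sequence is omitted. In Sections \ref{S2}--\ref{S4} we fix an admissible sequence, and all statements refer to its terms with $R$ sufficiently large. Constants denoted by $C$ may depend on the sequence unless we say otherwise.

In case (A) we have $\alpha^2=\gamma^2+O(\delta)$. In case (B) we have $\arg\alpha^2\to0$ and $|\alpha|\ge|\kappa|$. In both cases $\Im\alpha^2\le0$, and
\begin{gather}
\delta/\cos\theta\le CR^{-2/7},\label{dcos}\\
\Re(-e^{i\theta}c)\ge-\Upsilon_0\delta+\delta^3\Re\alpha^2\ge-2\Upsilon_0\delta .\label{half}
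\end{gather}
We choose $\alpha$ with $\Re\alpha\ge0$, so that $|\alpha|\le1$ or $|\arg\alpha|\le\pi/8$. The derivative of the Dirichlet Green function of $d^2/dy^2-\alpha^2$ is then bounded by $Ce^{-|\alpha||y-y'|/2}$. Hence, for $\phi\in H^2\cap H^1_0$,
\begin{equation}\label{green}
\|\phi'\|_\infty+(1+|\alpha|)^{1/2}\|\phi'\|_2\le C\|\omega\|_1 .
\end{equation}
Let $\zeta_\pm=\sinh(\alpha(1\pm y))/\sinh2\alpha$, which means $(1\pm y)/2$ when $\alpha=0$. Then $\phi'(\pm1)=\pm\int\zeta_\pm\omega$, and with an absolute constant
\begin{equation}\label{zeta}
|\zeta_\pm|\le C,\qquad|\zeta_\pm-e^{-\alpha d_\pm}|+|\zeta_\mp|\le Cd_\pm .
\end{equation}

For $\phi\in H^1_0$, Hardy's inequality and an integration by parts give
\begin{equation}\label{H}
\mathcal H(\phi):=\|\phi'\|_2^2+\int\frac{U''}U|\phi|^2=\int U^2\Big|\Big(\frac\phi U\Big)'\Big|^2 .
\end{equation}
Thus $\mathcal H\ge0$, and $\mathcal H$ vanishes only on the multiples of $U$.

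\subsection{The case $|c|\cos\theta\gg\delta$}

The form associated with the inviscid operator is
\[
\mathcal Q(\phi)=\|\phi'\|_2^2+\alpha^2\|\phi\|_2^2+\int\frac{U''}{U-c}|\phi|^2 .
\]

\begin{lemma}\label{Linv}
Let $m=\min(|c|,1)\cos\theta$, and suppose that $m/\delta\to\infty$. Then $|U-c|\ge m/4$, and for all $\phi\in H^1_0$
\begin{equation}\label{inv}
m\Big\|\frac\phi{U-c}\Big\|_2^2\le C\big(|\mathcal Q(\phi)|+\delta\|\phi\|_2^2\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{half}, $|U-c|\ge U\cos\theta-2\Upsilon_0\delta$. Adding $\cos\theta$ times the inequality $|U-c|\ge|c|-U$ gives the first assertion.

If $\Re c\ge|c|/2$, then \eqref{half} gives $\Im c\ge m/4$. The same bound is obvious if $\Im c\ge|c|/2$. In these two cases \eqref{inv} follows from
\[
-\Im\mathcal Q(\phi)\ge\Im c\int|U''|\,\Big|\frac{\phi}{U-c}\Big|^2 .
\]
In the remaining case $-\pi/6<\arg(-c)<2\pi/3$, so that $|U-c|\ge U/2$. Write
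\[
\mathcal Q(\phi)=\mathcal H(\phi)+\alpha^2\|\phi\|_2^2+\int\frac{-c}{U-c}\,\frac{|U''|}U|\phi|^2 .
\]
The argument of $-c/(U-c)$ lies between $0$ and $\arg(-c)$. Up to an error $O(\delta)\|\phi\|_2^2$, all the terms and integrands therefore lie in the sector $-\pi/6\le\arg\le2\pi/3$, whose opening is less than $\pi$. Hence
\[
|c|\int\frac{|\phi|^2}{U|U-c|}\le C\big(|\mathcal Q(\phi)|+\delta\|\phi\|_2^2\big),
\]
which implies \eqref{inv}.
\end{proof}

\section{Dirichlet Schr\"odinger operators}\label{S3}

Let $\rho=|U-c|+\delta$. From now on $\LL^{-1}$ denotes the inverse of $\LL$ on $H^2\cap H^1_0$.

\begin{proposition}\label{Pdir}
If $\Upsilon_0$ is sufficiently small, then $\LL^{-1}$ exists. Moreover, there exist $C$ and $K_0\ge1$, depending only on $U$, such that the following hold.
\begin{enumerate}
\item[(a)] If $v=\LL^{-1}f$, then $\|\rho v\|_2+\delta^2\|v'\|_2\le C\|f\|_2$.
\item[(b)] If $\mu=(U+\ell)^j$ with $j\in\{-1,3\}$ and $K_0\delta\le\ell\le1$, then $\|\mu\rho\,\LL^{-1}f\|_2\le C\|\mu f\|_2$.
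\item[(c)] If $v\in H^1_0$, $h\in L^2$ and $\LL v=\varepsilon h'$, then $\delta^{-1}\|v\|_2+\|v'\|_2\le C\|h\|_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{Step 1: We prove (a).}
Let $v\in H^2\cap H^1_0$, $f=\LL v$ and $P=e^{i\theta}(U-c)$. Then $-\delta^3v''+Pv=e^{i\theta}f$ and $\Re P\ge U\cos\theta-2\Upsilon_0\delta$. Set
\[
a_0=\delta\|v\|_2,\qquad a_1=\delta^2\|v'\|_2,\qquad p=\|Pv\|_2 .
\]
Multiply the equation by $\bar v$ and by $\bar P\bar v$, integrate, and take real parts. This gives
\[
a_1^2\le a_0\|f\|_2+2\Upsilon_0a_0^2,\qquad p^2\le p\|f\|_2+2\Upsilon_0a_1^2+Ca_0a_1 .
\]
On the set $E=\{|P|\le\delta\}$ we have $U\le2\delta/\cos\theta$, which tends to zero by \eqref{dcos}. Thus $E$ lies near the walls, where $|U'|$ is bounded below, and so $|E|\le C\delta$. Consequently
\[
a_0^2\le p^2+\delta^2|E|\,\|v\|_\infty^2\le p^2+Ca_0a_1 .
\]
The last two inequalities give $a_0+p\le C(\|f\|_2+a_1)$. For small $\Upsilon_0$ the first one then gives $a_1\le C\|f\|_2$. This proves (a), and $\LL$ is invertible by the Fredholm alternative.

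\step{Step 2: We prove (b) and (c).}
Since $|\mu'|\le C\mu/\ell$ and $|\mu''|\le C\mu/\ell^2$, we have
\[
\|\LL(\mu v)-\mu\LL v\|_2\le\frac C{K_0}\big(\delta\|\mu v\|_2+\delta^2\|(\mu v)'\|_2\big).
\]
For large $K_0$, (b) follows by applying (a) to $\mu v$.

In (c), the identity $\int vf=-\varepsilon\int h\,(\LL^{-1}f)'$ and (a) give $\|v\|_2\le C\delta\|h\|_2$. Testing the equation with $e^{i\theta}\bar v$ gives
\[
\delta^3\|v'\|_2^2\le\delta^3\|h\|_2\|v'\|_2+2\Upsilon_0\delta\|v\|_2^2,
\]
and the bound on $v'$ follows.
\end{proof}

\section{No-slip Schr\"odinger operators}\label{S4}

\subsection{Preliminaries}

Let
\[
F(\xi)=\int_\xi^{+\infty}\Ai,\qquad\Phi(\xi)=-\frac{\Ai'(\xi)}{F(\xi)} .
\]
The zeros of $\Ai$ and $\Ai'$ are real and negative. The classical expansions of the Airy function give, uniformly for $|\arg\xi|\le\pi-\eta$ with any $\eta>0$,
\begin{equation}\label{asy}
\frac{\Ai(\xi)}{F(\xi)}\sim\xi^{1/2},\qquad\Phi(\xi)=\xi+\xi^{-1/2}+O(|\xi|^{-2})\qquad\text{as }|\xi|\to\infty .
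\end{equation}
We use one further known fact. The function $A_0(z)=F(e^{i\pi/6}z)$ has no zeros in $\{\Im z\le0\}$ \cite{Wa}, and $\Re(A_0'/A_0)<0$ in this half-plane (see \cite{CLWZ}, which follows \cite{Ro}). Equivalently,
\begin{equation}\label{rom}
F(\xi)\ne0\quad\text{and}\quad-\frac{2\pi}3<\arg\frac{\Ai(\xi)}{F(\xi)}<\frac\pi3\qquad\text{for }-\frac{5\pi}6\le\arg\xi\le\frac\pi6 .
\end{equation}
By conjugation, $F$ has no zeros in the sector $|\arg\xi|\le5\pi/6$. For $\theta\in[0,\pi/2]$ this sector contains the half-plane
\[
\Pi_\theta=\{\xi:\ \Re(e^{2i\theta/3}\xi)\ge0\}.
\]

\begin{lemma}\label{Lairy}
\begin{enumerate}
\item[(a)] If $\theta\in[0,\pi/2]$, $\xi\in\Pi_\theta$ and $a\ge0$, then
\[
J(\xi,\theta,a):=\int_0^\infty e^{-aY}\Ai(\xi+e^{i\theta/3}Y)\,dY\ne0 .
\]
\item[(b)] If $0\le\arg\xi\le2\pi/3$, then $0\le\arg\Phi(\xi)\le\arg\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
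(a) The function $\arg(\Ai/F)$ is bounded and harmonic in $-5\pi/6<\arg\xi<0$, and it vanishes on $\R_+$. By \eqref{rom} and the maximum principle,
\[
-\tfrac45|\arg\xi|\le\arg(\Ai/F)\le\tfrac25|\arg\xi|
\]
in this sector. The conjugate bounds hold above the real axis. On $\Pi_\theta$ we have $-\frac\pi2-\frac{2\theta}3\le\arg\xi\le\frac\pi2-\frac{2\theta}3$, and therefore
\[
-\frac{2\pi}5-\frac\theta5\le\arg\frac{\Ai}F+\frac\theta3\le\max\Big(\frac\pi5+\frac{3\theta}5,\frac{2\pi}5\Big).
\]
Hence $\Re(e^{i\theta/3}\Ai/F)\ge0$ on $\Pi_\theta$. The ray $\xi+e^{i\theta/3}\R_+$ stays in $\Pi_\theta$, so $|F|$ decreases to zero along it. The claim now follows from
\[
e^{i\theta/3}J=F(\xi)-a\int_0^\infty e^{-aY}F(\xi+e^{i\theta/3}Y)\,dY .
\]

(b) Let $\xi=te^{2\pi i/3}$ with $t\ge0$. The formula $\Ai(\xi)=\frac12e^{i\pi/3}(\Ai(t)-i\Bi(t))$ gives
\[
F(\xi)=\frac13+\frac12\int_0^t(\Ai-i\Bi),\qquad-\Ai'(\xi)=\frac12e^{-i\pi/3}\big(-\Ai'(t)+i\Bi'(t)\big).
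\]
On $\R_+$ the functions $\Ai$, $\Bi$, $-\Ai'$ and $\Bi'$ are positive, and $-\Bi'/\Ai'$ increases from the value $\sqrt3$. Thus $\arg F(\xi)\in(-\pi/2,0]$ and $\arg(-\Ai'(\xi))\in[0,\pi/6)$. It follows that $0\le\arg\Phi\le2\pi/3$ on this ray. On $\R_+$ we have $\arg\Phi=0$. By \eqref{asy}, $\arg\Phi$ is bounded in the sector between the two rays, and the maximum principle gives (b).
\end{proof}

\subsection{The boundary terms}

Let $w_\pm$ solve $\LL w_\pm=0$ with $w_\pm(\pm1)=1$ and $w_\pm(\mp1)=0$. Set
\[
\xi=-e^{i\theta/3}c/\delta .
\]
By \eqref{half}, $\xi$ lies within distance $2\Upsilon_0$ of $\Pi_\theta$.

\begin{proposition}\label{Pns}
If $\Upsilon_0$ is sufficiently small, then $\int d\,|w_\pm|\le C\delta^2$, and every solution $w$ of $\LL w=0$ satisfies
\begin{equation}\label{ns}
\int\Big(1+\frac d\delta\Big)|w|\le C\sum_\pm\Big|\int\zeta_\pm w\Big| .
\end{equation}
Suppose in addition that $\xi$ and $\theta$ converge, that $\alpha\delta\to0$, and that $\int\zeta_\pm w\to m_\pm$. Then
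\begin{equation}\label{nslim}
\frac1\delta\int(U-c)w-e^{-i\theta/3}\sum_\pm m_\pm\,g_\pm^{2/3}\,\Phi(g_\pm^{-2/3}\xi)\to0 .
\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1: We estimate $w_\pm$.}
In Steps 1 and 2 the constants depend only on $U$. Let $\sigma=(\delta^{-2}-c/\varepsilon)^{1/2}$. By \eqref{half},
\[
|\arg\sigma|\le\pi/4,\qquad|\alpha|+\delta^{-1}\le C|\sigma|,\qquad \delta^3|\sigma|^2\le|c|+\delta .
\]
Write $w_\pm=w^0_\pm+w^1_\pm$, where $w^0_\pm=\sinh(\sigma(1\pm y))/\sinh2\sigma$. Then $|w^0_\pm|\le Ce^{-|\sigma|d_\pm/2}$ and
\[
w^1_\pm=-\LL^{-1}\big[(U-\varepsilon\delta^{-2})w^0_\pm\big].
\]
Proposition \ref{Pdir}(b), with $j=3$ and $\ell=K_0\delta$, gives $\|(1+d/\delta)^3\rho w^1_\pm\|_2\le C\delta|\sigma|^{-1/2}$. Since $|c|+\delta\le\rho+U\le C(1+d/\delta)\rho$, we obtain
\begin{equation}\label{w1}
\|(1+d/\delta)^2w^1_\pm\|_2\le\frac{C|\sigma|^{-1/2}}{(\delta|\sigma|)^{2}},\qquad\int\Big(1+\frac d\delta\Big)|w^1_\pm|\le\frac{C|\sigma|^{-1}}{(\delta|\sigma|)^{3/2}} .
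\end{equation}
Thus $\int(1+d/\delta)|w_\pm|\le C/|\sigma|$, which gives the first assertion. To prove \eqref{ns} it remains to bound the inverse of the matrix $M=(\sigma\int\zeta_iw_j)_{i,j=\pm}$.

\step{Step 2: The case where $\delta|\sigma|$ is large.}
By \eqref{zeta} and \eqref{w1},
\[
M=\frac\sigma{\sigma+\alpha}\,\mathrm{Id}+O\big(|\sigma|^{-1}+(\delta|\sigma|)^{-3/2}\big).
\]
Hence $M^{-1}$ is bounded when $\delta|\sigma|\ge K_1$, for some $K_1$ depending only on $U$.

\step{Step 3: The case where $\delta|\sigma|$ is bounded.}
After passing to a subsequence, $\xi$ and $\theta$ converge and $\alpha\delta\to a\ge0$. We denote the limits of $\xi$ and $\theta$ by the same letters. Near the wall $y=\pm1$ use the variable $Y=d_\pm/\delta$. By \eqref{w1}, the functions $w_+$ and $w_-$ are bounded in $L^2((1+Y)^4dY)$ on each half of the channel. Since they solve $\LL w=0$, a subsequence converges locally uniformly, and also in $L^1((1+Y)dY)$. The limits are square integrable solutions of
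\[
W''=(e^{i\theta}g_\pm Y+e^{2i\theta/3}\xi)W .
\]
They are therefore multiples of
\[
W_\pm(Y)=\Ai\big(g_\pm^{-2/3}\xi+g_\pm^{1/3}e^{i\theta/3}Y\big).
\]
If $\delta|\sigma|\le K_1$, then $\xi$ and $a$ lie in a bounded set depending only on $U$. By Lemma \ref{Lairy}(a) and compactness, we can choose $\Upsilon_0$ so small that
\[
W_\pm(0)\ne0,\qquad J(g_\pm^{-2/3}\xi,\theta,g_\pm^{-1/3}a)\ne0 .
\]
Then $w_\pm$ tends to $W_\pm/W_\pm(0)$ at its own wall and to zero at the other one. By \eqref{zeta}, $M$ tends to a diagonal matrix with nonzero entries. This proves \eqref{ns}.

By \eqref{asy} and \eqref{rom}, we may decrease $\Upsilon_0$ so that $F(g_\pm^{-2/3}\xi)\ne0$ for all $\xi$ within distance $2\Upsilon_0$ of some $\Pi_\theta$. Under the additional assumptions $\delta|\sigma|$ is bounded and $a=0$. Near $y=\pm1$ the function $\delta w$ then tends to $m_\pm W_\pm/\int_0^\infty W_\pm$. Since
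\[
\frac{\int_0^\infty(g_\pm Y+e^{-i\theta/3}\xi)W_\pm\,dY}{\int_0^\infty W_\pm\,dY}=\frac{-e^{-i\theta}W_\pm'(0)}{\int_0^\infty W_\pm\,dY}=e^{-i\theta/3}g_\pm^{2/3}\Phi(g_\pm^{-2/3}\xi),
\]
we obtain \eqref{nslim}.
\end{proof}

The constant $\Upsilon_0$ is now fixed. We apply the proposition as follows. Let $\phi\in H^4\cap H^2_0$ and $\LL\omega=f$. Then $\int\zeta_\pm\omega=0$, and \eqref{ns} gives
\begin{equation}\label{dec}
\omega=\omega_1+\omega_2,\qquad\omega_1=\LL^{-1}f,\qquad\LL\omega_2=0,\qquad\int\Big(1+\frac d\delta\Big)|\omega_2|\le C\|\omega_1\|_1 .
\end{equation}

\section{The Orr--Sommerfeld operator}\label{S5}

\subsection{Introduction}

Let $I=\int U^2$, and set
\begin{gather*}
\Psi(\xi)=\sum_\pm g_\pm^{5/3}\,\Phi(g_\pm^{-2/3}\xi),\\
\mathfrak D(k,\hat\gamma,\hat s)=\Psi(\hat sk^{-2/3})-Ik^{1/3}(k^2-\hat\gamma^2).
\end{gather*}
For symmetric $U$ and $\hat\gamma=0$, the equation $\mathfrak D=0$ is the classical relation of the lower branch \cite{DR}. By a \emph{root} we mean a solution of $\mathfrak D=0$ with $\hat\gamma\in\R$, $\arg k\in[0,\pi/2)$ and $\Re\hat s\ge-\Upsilon_0|k|^{2/3}$. We prove two propositions.

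\begin{proposition}\label{P1}
Suppose that \eqref{OS} has a nonzero solution for every term of an admissible sequence. Then case (A) holds, $\hat\gamma$ and $\hat s$ are bounded, and every limit point of $(k,\hat\gamma,\hat s)$ is a root.
\end{proposition}

\begin{proposition}\label{P2}
Let $\gamma=0$, $0<\arg k_0<\pi/2$ and $\Re\hat s_0\ge0$. For large $R$ there exist holomorphic functions $\mathfrak D_R(k,\hat s)$, defined on a fixed neighborhood of $(k_0,\hat s_0)$, which converge uniformly to $\mathfrak D(k,0,\hat s)$ as $R\to\infty$. At each zero of $\mathfrak D_R$, equation \eqref{OS} has a nonzero solution.
\end{proposition}

\subsection{Estimates for $|c|\cos\theta\gg\delta$}

\begin{lemma}\label{Lfar}
Under the assumptions of Proposition \ref{P1}, $|c|\le CR^{-2/7}$.
\end{lemma}

\begin{proof}
Otherwise \eqref{dcos} shows that $m/\delta\to\infty$ along a subsequence, with $m$ as in Lemma \ref{Linv}. Use \eqref{dec} with $f=U''\phi$, and set
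\[
h=\frac\phi{U-c},\qquad G=U''h\in H^1_0,\qquad v=\omega_1-G .
\]
Then $\LL v=\varepsilon G''$ and $\|G'\|_2\le C(\|\phi'\|_2+\|h\|_2)/m$. By \eqref{green}, \eqref{dec} and Proposition \ref{Pdir}(c),
\[
\|\phi'\|_\infty\le C\|\omega_1\|_2\le C\|h\|_2+C\frac\delta m\big(\|\phi'\|_2+\|h\|_2\big).
\]
The last term can be absorbed. Using Proposition \ref{Pdir}(c) once more, we obtain
\begin{equation}\label{far}
\|\phi'\|_\infty+\|\omega_1\|_2+m\|\omega_1'\|_2\le C\|h\|_2 .
\end{equation}
Since $(U-c)v=\varepsilon\omega_1''$, we have
\[
\mathcal Q(\phi)=\int(G-\omega)\bar\phi=\varepsilon\int\omega_1'\Big(\frac{\bar\phi}{U-c}\Big)'-\int\omega_2\bar\phi .
\]
By \eqref{far}, \eqref{dec} and the bound $|\phi|\le d\,\|\phi'\|_\infty$,
\[
|\mathcal Q(\phi)|+\delta\|\phi\|_2^2\le C(\delta^3m^{-2}+\delta)\|h\|_2^2=o(m)\|h\|_2^2 .
\]
Lemma \ref{Linv} now gives $\phi=0$, a contradiction.
\end{proof}

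\subsection{Estimates for $|c|=O(R^{-2/7})$}

The next lemma includes a source term, which is needed for Proposition \ref{P2}.

\begin{lemma}\label{Lnear}
Consider an admissible sequence with $|c|\le CR^{-2/7}$. Let $\phi\in H^4\cap H^2_0$ and $\eta\in\C$ satisfy
\begin{equation}\label{inh}
\LL\omega=U''\phi+\eta U,\qquad\|\phi'\|_2+|\eta|=1 .
\end{equation}
Suppose that either $\eta=0$ for all terms or $\alpha\to0$. Then, along a subsequence, $\alpha\to0$, $\eta\to0$, and $\phi\to\tau U$ in $H^1$ for some $\tau\ne0$. Moreover, with the notation of \eqref{dec}, $\int\zeta_\pm\omega_2\to\tau g_\pm$ and
\begin{equation}\label{bal}
\int(U-c)\omega_2+\eta\int U+\alpha^2(\tau I+o(1))=O(\delta^2).
\end{equation}
\end{lemma}

\begin{proof}
\step{Step 1: We prove that $\alpha$ and $\|\omega\|_1$ are bounded.}
Let $f=U''\phi+\eta U$ and $\ell=|c|+K_0\delta$, so that $\ell\le CR^{-2/7}$. Proposition \ref{Pdir}(b) and Hardy's inequality give
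\[
\Big\|\frac{\rho\,\omega_1}{U+\ell}\Big\|_2\le C .
\]
On $\{U\ge2\ell\}$ we have $\rho\ge(U+\ell)/3$. The set $\{U<2\ell\}$ lies near the walls, so the integral of $\rho^{-2}$ over it is at most $C/\delta$. Hence
\begin{equation}\label{split}
\|\omega_1\|_{L^2(U\ge2\ell)}\le C,\qquad\|\omega_1\|_{L^1(U<2\ell)}\le C\ell\delta^{-1/2}\le CR^{-5/42}|\kappa|^{1/6}.
\end{equation}
Recall that $|\kappa|\le1+|\alpha|$. If $\eta=0$, then \eqref{green} and \eqref{dec} give
\[
1=\|\phi'\|_2\le C(1+|\alpha|)^{-1/2}(1+|\alpha|)^{1/6}.
\]
Thus $\alpha$ is bounded in both cases. By \eqref{split} and \eqref{dec}, so is $\|\omega\|_1$.

\step{Step 2: We identify the limit.}
The functions $\phi''$ are bounded in $L^1$. Along a subsequence we therefore have $\phi\to\phi_*$ in $H^1_0$, $\eta\to\eta_*$ and $\alpha^2\to\alpha_*^2\ge0$, with $\|\phi_*'\|_2+|\eta_*|=1$. By \eqref{split} we may assume that $\omega_1$ converges weakly in $L^1$ to some $\omega_*\in L^2$. By \eqref{dec}, $\omega_2\to0$ in $L^1_{loc}(-1,1)$. Passing to the limit in the sense of distributions gives
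\[
\omega_*=\phi_*''-\alpha_*^2\phi_*,\qquad U\omega_*=U''\phi_*+\eta_*U .
\]
If $\alpha_*=0$, integration of the second equation gives $\eta_*=0$, since $U$ and $\phi_*$ both vanish at $\pm1$. So $\eta_*=0$ in either case. Multiplication by $\bar\phi_*/U$ now yields
\[
\mathcal H(\phi_*)+\alpha_*^2\|\phi_*\|_2^2=0 .
\]
By \eqref{H}, $\alpha_*=0$ and $\phi_*=\tau U$ with $\tau\ne0$. It follows that
\[
\int\zeta_\pm\omega_2=-\int\zeta_\pm\omega_1\to-\tau\int\frac{1\pm y}2\,U''=\tau g_\pm .
\]

\step{Step 3: We prove \eqref{bal}.}
Since $\phi\in H^2_0$, integration by parts gives
\[
\int\big[(U-c)\omega-U''\phi\big]=-\alpha^2\int(U-c)\phi=-\alpha^2(\tau I+o(1)).
\]
The left-hand side equals $\int(U-c)\omega_2+\eta\int U+\int[(U-c)\omega_1-f]$. By Green's formula,
\[
\int\big[(U-c)\omega_1-f\big]=\varepsilon\big[\omega_1'\big]_{-1}^1=-\int f\,(w_++w_-).
\]
This is $O(\delta^2)$ by Proposition \ref{Pns}, because $|f|\le Cd$ by \eqref{green}.
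\end{proof}

If (A) holds and $\hat\gamma$ and $\hat s$ converge, then $\xi-\hat sk^{-2/3}\to0$. In this case we multiply \eqref{bal} by $R^{2/7}$ and use \eqref{nslim} with $m_\pm=\tau g_\pm$. The result is
\begin{equation}\label{lim}
R^{2/7}\eta\int U+\tau k^{-1/3}\,\mathfrak D(k,\hat\gamma,\hat s)\to0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{P1}]
By Lemma \ref{Lfar}, we can apply Lemma \ref{Lnear} with $\eta=0$ to any subsequence. By \eqref{dec},
\[
\Big|\int(U-c)\omega_2\Big|\le C(|c|+\delta)\le CR^{-2/7},
\]
so \eqref{bal} gives $|\alpha|^2\le CR^{-2/7}$. This excludes case (B), in which $|\alpha|^2\ge|k|^2R^{-2/7}$. In case (A) it shows that $\hat\gamma$ is bounded. The bound on $c$ then shows that $\hat s$ is bounded, and \eqref{lim} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Fix a small closed neighborhood of $(k_0,\hat s_0)$ on which $0<\arg k<\pi/2$ and $\Re\hat s\ge-\Upsilon_0|k|^{2/3}$. The map
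\[
(\phi,\eta)\mapsto\Big(\LL\omega-U''\phi-\eta U,\ \int U\phi\Big)
\]
from $(H^4\cap H^2_0)\times\C$ to $L^2\times\C$ is Fredholm of index zero and holomorphic in $(k,\hat s)$. For large $R$ it is injective throughout the neighborhood. Indeed, Lemma \ref{Lnear} shows that a sequence of solutions of \eqref{inh} cannot have $\int U\phi\to0$.

Let $(\phi,\eta)$ be the preimage of $(0,I)$, and define
\[
\mathfrak D_R=-k^{1/3}R^{2/7}\eta\int U .
\]
Consider any sequence with $R\to\infty$ and $(k,\hat s)$ convergent. The preceding observation shows that $\|\phi'\|_2+|\eta|$ is bounded, and this quantity is bounded below because $\int U\phi=I$. After normalization, Lemma \ref{Lnear} and \eqref{lim} give $\phi\to U$ and $\mathfrak D_R-\mathfrak D\to0$. Hence the convergence is uniform. If $\mathfrak D_R=0$, then $\eta=0$ and $\phi$ solves \eqref{OS2}.
\end{proof}

\subsection{The roots of the limiting relation}

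By \eqref{asy},
\begin{equation}\label{Psi}
\Psi(\xi)=G_1\xi+G_2\xi^{-1/2}+O(|\xi|^{-2}),\qquad G_j=g_+^j+g_-^j .
\end{equation}

\begin{lemma}\label{Lroots}
There exist $0<r_0<r_1$ with the following properties.
\begin{enumerate}
\item[(a)] There is no root with $\Re\hat s\ge0$ on the arc $\{|k|=r_0,\ \theta\le\pi/4\}$ or on the ray $\{|k|\ge r_0,\ \theta=\pi/4\}$.
\item[(b)] There is no root with $|k|\ge r_1$, $\theta\ge\pi/4$ and $|k|\,\Re k\ge1$.
\item[(c)] For large $\hat\Omega$ there is a root $(k(\hat\Omega),0,-i\hat\Omega)$ with $\Im k(\hat\Omega)>0$ and $\Re k(\hat\Omega)>0$, and $\Re k(\hat\Omega)\to0$ as $\hat\Omega\to\infty$. Arbitrarily close to it there are roots with $\hat\gamma=0$ and $\Re\hat s>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\xi=\hat sk^{-2/3}$ and $Z=Ik^{1/3}(k^2-\hat\gamma^2)$.

(a) Here $\xi\in\Pi_\theta$ with $\theta\le\pi/4$, so $-2\pi/3\le\arg\xi\le\pi/2$. By Lemma \ref{Lairy}(b), its conjugate, and \eqref{Psi},
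\[
-\frac{2\pi}3\le\arg\Psi(\xi)\le\frac\pi2,\qquad|\Psi(\xi)|\ge C^{-1}.
\]
On the ray, $\arg Z\in[7\pi/12,13\pi/12]$. The same is true on the arc when $|\hat\gamma|\ge2r_0$. This interval is disjoint from the preceding one modulo $2\pi$. On the arc with $|\hat\gamma|\le2r_0$ we have $|Z|\le5Ir_0^{7/3}$, which is less than $C^{-1}$ for small $r_0$.

(b) For $\theta\ge\pi/4$ we have $|Z|\ge I|k|^{7/3}$. A root with $|k|$ large therefore has $|\xi|\ge|k|^{7/3}/C$, and \eqref{Psi} gives
\[
G_1\hat s=Ik(k^2-\hat\gamma^2)+O(|k|^{-1/2}).
\]
Since $\cos3\theta\le-\cos\theta$ on $[\pi/4,\pi/2]$, it follows that
\[
G_1\Re\hat s\le-I|k|^2\,\Re k+C\le-I|k|+C .
\]
For large $|k|$ this contradicts $\Re\hat s\ge-\Upsilon_0|k|^{2/3}$.

(c) Let $\hat\alpha=(G_1\hat\Omega/I)^{1/3}$. For $|k-i\hat\alpha|\le1$ and $|\hat s+i\hat\Omega|\le1$, the argument of $\xi$ is close to $-5\pi/6$. By \eqref{Psi}, the equation $\mathfrak D=0$ with $\hat\gamma=0$ reads
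\[
Ik^3=G_1\hat s+G_2k\hat s^{-1/2}+O(\hat\alpha^{-4}).
\]
By Rouch\'e's theorem it has exactly one solution $k$ in the disc, which depends continuously on $\hat s$. At $\hat s=-i\hat\Omega$ this solution is
\[
k=i\hat\alpha+\frac{G_2\,e^{-i\pi/4}}{3I\hat\alpha\,\hat\Omega^{1/2}}\,(1+o(1)).
\]
Both assertions follow.
\end{proof}

\section{Proof of the main theorems}\label{S6}

\subsection{Semigroup estimates}

Let $\mathcal D=\{|\kappa|<1/4\}\cup\{|\Re\kappa|<|\kappa|/100\}$. For $\kappa\in\mathcal D$ and $\gamma\in\R$, equip $H^1_0(-1,1)$ with the norm
\[
\|\phi\|_{\kappa,\gamma}^2=\|\phi'\|_2^2+\Lambda\|\phi\|_2^2,\qquad\Lambda=|\kappa|^2+\gamma^2 .
\]
Let $L=L_{\kappa,\gamma}$ be the operator on $H^1_0$ with domain $H^3\cap H^2_0$ defined by
\[
\Big(\frac{d^2}{dy^2}-\alpha^2\Big)L\phi=\frac1R\Big(\frac{d^2}{dy^2}-\alpha^2\Big)\omega-\kappa U\omega+\kappa U''\phi .
\]
Its eigenvalue problem is \eqref{OS}.

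\begin{lemma}\label{Lsg}
The operator $L$ has compact resolvent and generates an analytic semigroup, which is holomorphic in $\kappa\in\mathcal D$. With constants depending only on $U$,
\begin{equation}\label{sg}
\|e^{tL}\|\le C\exp\Big(C_1|\kappa|t-\frac{\Lambda t}{C_1R}\Big).
\end{equation}
Fix $R$, a compact set of parameters $(\kappa,\gamma)$, and a continuous real function $\lambda$ on this set. If the spectrum of $L$ lies in $\{\Re s<\lambda\}$ at each point of the set, then $\|e^{tL}\|\le C_Re^{\lambda t}$ on it.
\end{lemma}

\begin{proof}
In weak form, $(s-L)\phi=f$ reads $s\,\mathfrak m(\phi,\cdot)+R^{-1}\mathfrak b(\phi,\cdot)+\mathfrak t(\phi,\cdot)=\mathfrak m(f,\cdot)$ on $H^2_0$. The corresponding quadratic forms are
\[
\mathfrak m=\|\phi'\|_2^2+\alpha^2\|\phi\|_2^2,\qquad\mathfrak b=\|\phi''\|_2^2+2\alpha^2\|\phi'\|_2^2+\alpha^4\|\phi\|_2^2,
\]
and a transport term with $|\mathfrak t|\le C|\kappa|\,\|\phi\|^2_{\kappa,\gamma}$. For $\kappa\in\mathcal D$, Poincar\'e's inequality shows that $\mathfrak m$ and $\mathfrak b$ have arguments in $[-\pi/24,\pi/24]$. It also shows that $|\mathfrak m|$ is comparable to $\|\phi\|_{\kappa,\gamma}^2$, and that $C|\mathfrak b|\ge\|\phi''\|_2^2+\Lambda\|\phi\|_{\kappa,\gamma}^2$.

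Let $s=s'+C_1|\kappa|-\Lambda/(C_1R)$ with $|\arg s'|\le2\pi/3$. For large $C_1$, the full form is the sum of $s'\mathfrak m$ and a form with argument in $[-\pi/12,\pi/12]$ and modulus at least $\|\phi''\|_2^2/(CR)$. The Lax--Milgram lemma gives $\|(s-L)^{-1}\|\le C/|s'|$. All the assertions now follow from the Dunford integral for $e^{tL}$. For the last one we use the local uniformity of the resolvent in the parameters.
\end{proof}

For $N=2$ write $\bu=(-\partial_y\psi,\partial_x\psi)$ with $\psi\in H^1_0(D)$, and abbreviate $L_{\kappa,0}$ to $L_\kappa$. If $\bu_0$ vanishes for $x<0$, so does $\psi_0$. The transform $\hat\psi_0(\kappa)=\int_0^\infty e^{-\kappa x}\psi_0\,dx$ then belongs to the Hardy class of the right half-plane, and
\begin{equation}\label{data}
\|\hat\psi_0(\kappa)\|_{\kappa,0}\le(2\Re\kappa)^{-1/2}\|\bu_0\|_{L^2(D)} .
\end{equation}
Formula \eqref{rep} holds on the imaginary axis by Fourier inversion. By the Paley--Wiener theorem it holds on nearby vertical lines to the right. For $t>0$, the Gaussian decay in \eqref{sg} then allows us to move the contour within $\mathcal D\cap\{\Re\kappa>0\}$. For large $R$, all the contours used below, and the regions between them and the imaginary axis, lie in $\mathcal D$.

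\subsection{Proof of Theorem \ref{T1}}

\step{Step 1: We locate the spectrum along a contour.}
Let $\Gamma$ be symmetric with respect to the real axis. In the variable $k$, its upper half consists of
\[
\{|k|=r_0,\ \theta\le\tfrac\pi4\},\qquad\{r_0\le|k|\le r_1,\ \theta=\tfrac\pi4\},\qquad\Big\{|k|\ge r_1,\ \cos\theta=\tfrac1{\sqrt2}\big(\tfrac{r_1}{|k|}\big)^{1/3}\Big\}.
\]
We may assume that $r_1\ge2$. With $b_0=r_0/\sqrt2$, we have on $\Gamma$
\begin{equation}\label{Gam}
b_0\le\Re k\le r_1^{1/3}|k|^{2/3}.
\end{equation}
We claim that there exist positive $\Upsilon_2$ and $R_0$ such that, for $R\ge R_0$, $k\in\Gamma$ and $\gamma\in\R$, all eigenvalues of $L$ satisfy
\begin{equation}\label{gap}
\Re\hat s<-\Upsilon_2|k|^{2/3}.
\end{equation}
Otherwise there is a sequence of eigenvalues on the upper half of $\Gamma$ with $R\to\infty$ and $\liminf|k|^{-2/3}\Re\hat s\ge0$. A subsequence is admissible. Proposition \ref{P1} then yields a root on $\Gamma$ with $\Re\hat s\ge0$, which contradicts Lemma \ref{Lroots}(a,b).

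\step{Step 2: We prove \eqref{main}.}
Fix $R\ge R_0$. We use \eqref{sg} when $|\kappa|+|\gamma|$ is large, and \eqref{gap} with the last assertion of Lemma \ref{Lsg} on the remaining compact set. This gives
\begin{equation}\label{sgG}
(1+|\gamma|)\,\|e^{tL}\|\le C_R\exp\big(-\Upsilon_2R^{-3/7}|k|^{2/3}t\big)\qquad(k\in\Gamma,\ t\ge1).
\end{equation}
Let $V_0=\Upsilon_2/(2r_1^{1/3})$. For $x\le v_0t$, \eqref{Gam} gives
\[
x\,\Re\kappa=-(v_0t-x)\Re\kappa+v_0t\,\Re\kappa\le-b_0R^{-1/7}(v_0t-x)+\tfrac12\Upsilon_2R^{-3/7}|k|^{2/3}t .
\]
Insert this, \eqref{sgG} and \eqref{data} into \eqref{rep}, and into the corresponding formula for $\bu$. We obtain \eqref{main} with $\Upsilon=\Upsilon_2r_0^{2/3}/4$.

For $N=3$, take the Fourier transform in $z$. The transform of $u_2$ is then given by \eqref{rep}, with $L_{\kappa,\gamma}$ in place of $L_\kappa$ and with the transform $\hat u_{0,2}$ of the initial normal velocity in place of $\hat\psi_0$. By incompressibility,
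\[
\|\hat u_{0,2}\|_{\kappa,\gamma}\le C(|\kappa|+|\gamma|)\|\hat\bu_0(\kappa,\gamma)\|_2 .
\]
The same computation and Plancherel's theorem in $z$ give the stated bound. \qed

\subsection{Proof of Theorem \ref{T2}}

\step{Step 1: We choose a contour.}
By Lemma \ref{Lroots}(c), there is a root $(k_*,0,\hat s_*)$ with $\Im k_*>0$, $\Re\hat s_*>0$ and $0<\Re k_*<b_0$. Write $\Re k_*=2b$.

On the line $\Re k=b$, with $\hat\gamma=0$, the roots form a bounded set by Lemma \ref{Lroots}(b) and \eqref{Psi}. Choose $V_1>V_0$ such that all of them satisfy $\Re\hat s<bV_1$, and set $v_1=V_1R^{-2/7}$.

Next choose a large $H>\Im k_*$, and let
\[
\Gamma_1=\{\Re k=2b,\ |\Im k|\le H\},\qquad\Gamma_2=\{\Re k=2b\,(|\Im k|/H)^{2/3},\ |\Im k|\ge H\}.
\]
We take $H$ so large that $V_1\Re k\le\frac12\Upsilon_0|k|^{2/3}$ on $\Gamma_2$. We also require that Lemma \ref{Lroots}(b) apply on $\Gamma_2$ and on the horizontal sides of the rectangle
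\[
\mathcal R=\{b\le\Re k\le2b,\ |\Im k|\le H\}.
\]
By Proposition \ref{P1}, for large $R$ the eigenvalues of $L_\kappa$ satisfy $\Re\hat s<-\Upsilon_0|k|^{2/3}$ on $\Gamma_2$ and on these sides. On the left side of $\mathcal R$ they satisfy $\Re\hat s<bV_1$.

Fix such an $R$, and let $\mu=2bR^{-1/7}$. Split \eqref{rep} as $\psi=\psi_1+\psi_2$ according to $\Gamma_1$ and $\Gamma_2$. Let $\bu_1$ and $\bu_2$ be the corresponding velocities. In the next two steps, constants may depend on $R$ and $\bu_0$ but not on $t\ge1$.

\step{Step 2: We bound $e^{-\mu x}\bu_1$ from below.}
By Proposition \ref{P2} and Hurwitz's theorem, for large $R$ the operator $L_{\kappa_*}$, where $\kappa_*=R^{-1/7}k_*$, has an eigenvalue $s_*$ with
\[
\Re s_*>\lambda:=\tfrac12R^{-3/7}\Re\hat s_* .
\]
Let $\phi_*$ be an eigenfunction. Since $\kappa_*$ is not real, there are real $\chi_1,\chi_2\in C^\infty_c(0,1)$ such that $\psi_0=\chi_1\Re\phi_*+\chi_2\Im\phi_*$ satisfies $\hat\psi_0(\kappa_*)=\phi_*$.

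For $\kappa$ near $\kappa_*$, the Riesz projection of $\hat\psi_0(\kappa)$ on the eigenvalues near $s_*$ stays away from zero. Hence $\|e^{tL_\kappa}\hat\psi_0(\kappa)\|_{\kappa,0}\ge e^{\lambda t}/C$ for these $\kappa$. By Plancherel's theorem,
\begin{equation}\label{low}
\|e^{-\mu x}\bu_1(t)\|_{L^2(D)}\ge e^{\lambda t}/C .
\end{equation}

\step{Step 3: We localize the growth.}
For $x\ge v_1t$, replace $\Gamma_1$ by the other three sides of $\mathcal R$. Lemma \ref{Lsg} gives
\[
e^{-\mu x}\|\bu_1(t,x,\cdot)\|_2\le Ce^{-\mu(x-v_1t)/2}+C\int_0^{\mu/2}e^{-\tau x}d\tau\le\frac C{1+x-v_1t}.
\]
For $x\le v_1t$, we argue on $\Gamma_2$ as in the proof of Theorem \ref{T1} and obtain
\[
e^{-\mu x}\|\bu_2(t,x,\cdot)\|_2\le C\int_{\Gamma_2}e^{-(\Re\kappa-\mu)(v_1t-x)}e^{-\Upsilon_0R^{-3/7}|k|^{2/3}/2}\,|d\kappa|\le\frac C{1+v_1t-x}.
\]
Finally, $e^{-\mu x}\bu(t)$ is bounded in $L^2(\{x<v_0t\})$ by Theorem \ref{T1}, since $2b<b_0$. These three bounds and \eqref{low} yield
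\[
\|\bu(t)\|_{L^2(\{v_0t<x<v_1t\})}\ge\|e^{-\mu x}\bu(t)\|_{L^2(\{v_0t<x<v_1t\})}\ge e^{\lambda t}/C-C .
\]
The theorem follows with $\Upsilon_1=\Re\hat s_*/4$. \qed

\subsection{Proof of Theorem \ref{T3}}

(a) By Duhamel's formula,
\[
e^{i\Omega t}\bu(t)=\int_0^te^{i\Omega\tau}S(\tau)\bff\,d\tau .
\]
On bounded time intervals, $e^{-bx}S(\tau)\bff$ is bounded in $L^2(D)$. This follows from \eqref{sg} and Plancherel's theorem on the line $\Re\kappa=b$. For large $\tau$ its norm in $L^2(\{x<X\})$ decays exponentially, by Theorem \ref{T1}. Hence the integral converges as $t\to\infty$.

(b) Take $\hat\Omega$ so large that $b_1:=\frac12\Re k(\hat\Omega)$ lies in $(0,b_0/3)$. Apply Proposition \ref{P2} and Hurwitz's theorem in the variable $k$. For large $R$, equation \eqref{OS} with $s=-i\Omega$ and $\gamma=0$ has a nonzero solution for some $\kappa$ with
\[
b_1R^{-1/7}<\Re\kappa<b_0R^{-1/7}.
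\]
By the Fredholm alternative, the transposed equation has a nonzero solution $\phi^\dagger\in H^4\cap H^2_0$.

Let $\psi_\Omega$ and $\psi_{\bff}$ be the stream functions of $\bu_\Omega$ and $\bff$. Since $S(t)\bff\to0$ locally, we can pass to the limit in the weak form of the equation. For $\varphi=\chi(x)\phi^\dagger(y)$ with $\chi\in C_c^\infty(\R)$, this gives
\[
\int_D\psi_\Omega\Big[-i\Omega\Delta\varphi-\Delta(U\partial_x\varphi)+U''\partial_x\varphi-\frac1R\Delta^2\varphi\Big]=\int_D\psi_{\bff}\,\Delta\varphi .
\]
Suppose that the growth estimate in (b) fails. Together with (a), this shows that $e^{-\kappa x}\psi_\Omega\in L^1(\R;L^2(-1,1))$. We may then let $\chi$ tend to $e^{-\kappa x}$, for which the bracket vanishes. Thus
\[
\int_D\psi_{\bff}\,e^{-\kappa x}\big((\phi^\dagger)''+\kappa^2\phi^\dagger\big)=0 .
\]
This linear condition on $\bff$ is nontrivial, because a nonzero element of $H^2_0$ cannot solve a homogeneous linear equation of second order. \qed

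\end{document}
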